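\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\def\bR{{\mathbb R}}\def\bZ{{\mathbb Z}}\def\bP{{\mathbb P}}
\def\bE{{\mathbb E}}\def\bF{{\mathbb F}}\def\bV{{\mathbb V}}
\def\cA{{\mathcal A}}\def\cC{{\mathcal C}}\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}\def\cG{{\mathcal G}}\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}\def\cN{{\mathcal N}}\def\cP{{\mathcal P}}
\def\one{{\mathbf 1}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Cube-root fluctuations on Delaunay triangulations]{Cube-root fluctuations for first-passage times\\ on Delaunay triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 60K35; Secondary: 60D05, 82B43}

\begin{abstract}
We study first-passage percolation on the Poisson--Delaunay triangulation of $\bR^d$, $d\geq2$, with i.i.d.\ edge times that have a stretched exponential moment. The time constant $\mu$ is positive if and only if the edges of zero time are subcritical. In this whole range and in every dimension, the first-passage time over a distance $n$ lies within $n^{1/3}$ of $\mu n$, up to a power of $\log n$. In the plane its variance is $n^{2/3}$ up to powers of $\log n$, so the fluctuation exponent is $1/3$ and the wandering exponent is $2/3$. The main tool is a coupling that cuts the environment along the interface between two competing sources and translates one side.
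\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historical background}
In first-passage percolation (FPP), introduced by Hammersley and Welsh \cite{HW}, the edges of a graph carry i.i.d.\ non-negative times, and one studies the least time $T_n$ needed to travel a distance $n$. Kingman's theorem \cite{Ki} shows that $T_n/n$ converges to a constant $\mu$. The variance of $T_n$ is expected to grow like $n^{2\chi}$, with $\chi=1/3$ in the plane \cite{KPZ}. This is known for exactly solvable last-passage models \cite{BDJ,J}. On $\bZ^d$, Kesten \cite{K93} proved that the variance is $O(n)$, and Benjamini, Kalai and Schramm \cite{BKS} gained a logarithm.

More is known for isotropic Riemannian FPP, where one integrates along curves a random density that has finite range of dependence and lies between two positive constants. Basu, Sidoravicius and Sly \cite{BSS23,BSS26} gave the variance bound $n^{1-\epsilon}$ in the plane, for some $\epsilon>0$, and Armstrong and Bou-Rabee \cite{AB} proved it in every dimension. Two recent unrefereed drafts \cite{Dr} on the planar Riemannian model state the upper bound $Cn^{2/3}$, with a reported formal verification, and a matching lower bound under an extra condition. We know these drafts only through the account in \cite{Sp}. The title of the first prompted us to consider two sources, and their methods may overlap with ours.

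Here we treat the Delaunay model of Vahidi-Asl and Wierman \cite{VW}. In the plane, Pimentel \cite{P} proved that $\mu>0$, that $\bV(T_n)\leq n^{1+\epsilon}$, and that $T_n$ is concentrated on every scale $n^{1/2+\epsilon}$. He assumed an exponential moment and an atom at zero smaller than $1-p_c^*$, where $p_c^*$ is a crossing threshold for the dual graph. Pimentel and Rossignol \cite{PR} then improved the variance bound to $O(n)$.

\subsection{The model}
Let $d\geq2$, and let $\cP$ be a Poisson process of intensity one in $\bR^d$. The \emph{tile} of a vertex $p\in\cP$ is its closed Voronoi cell. The Delaunay graph $\cD$ joins two vertices by a straight edge when their tiles share a face. Given $\cP$, the edges receive independent times $\tau_e\geq0$ with distribution function $\bF$. We always assume that
\begin{equation}\label{moment}
\bE\exp(\tau_e^\alpha)<\infty\quad\text{for some }\alpha>0.
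\end{equation}
The time of a path is $t(\gamma)=\sum_{e\in\gamma}\tau_e$. For $x\in\bR^d$ let $v(x)$ be the nearest vertex, with ties broken lexicographically. The first-passage time $T(x,y)$ is the infimum of $t(\gamma)$ over paths from $v(x)$ to $v(y)$, and a path that attains it is a \emph{geodesic}. We set
\[
T_n=T(0,ne_1),\qquad \mu=\lim_{n\to\infty}\frac{\bE T_n}{n}=\inf_{n>0}\frac{\bE T_n}{n}.
\]
The constant $\mu$ is finite by Lemma \ref{regular} below, and $T_n/n\to\mu$ in probability by Kingman's theorem. We write $B(x,r)$ for a Euclidean ball, $B(r)=B(0,r)$, and $\bV$ for the variance.

\subsection{The percolation threshold and the main result}
Let $p_c$ be the critical parameter for the existence of an infinite cluster in Bernoulli bond percolation on $\cD$. It is positive (see the Appendix).

\begin{theorem}\label{main}
Assume \eqref{moment}. Then
\begin{equation}\label{positive}
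\mu>0\quad\text{if and only if}\quad\bF(0)<p_c.
\end{equation}
If $\bF(0)<p_c$, there are $\kappa,\nu>0$ such that the following hold for all large $n$.
\begin{itemize}
\item In every dimension $d\geq2$,
\begin{equation}\label{tail}
\bP\big(|T_n-\mu n|\geq xn^{1/3}\big)\leq e^{-x^\nu}\quad\text{for all }x\geq(\log n)^\kappa,
\end{equation}
and
\begin{equation}\label{upper}
\bV(T_n)\leq n^{2/3}(\log n)^\kappa.
\end{equation}
\item In dimension $d=2$,
\begin{equation}\label{lower}
\bV(T_n)\geq n^{2/3}(\log n)^{-\kappa}.
\end{equation}
\end{itemize}
\end{theorem}

Thus in the plane $\chi$ exists and equals $1/3$. The hypotheses of \cite{P} imply $\mu>0$, so the theorem applies whenever they hold. The law $\bF$ may have atoms. It may even be a point mass, in which case $T$ is a multiple of the graph distance. The criterion \eqref{positive} is the analogue of Kesten's criterion on $\bZ^d$ \cite{K86}.

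For $d\geq3$ the exponent $1/3$ is not expected to be sharp, but the best previous bound we know for an isotropic model is the exponent $(1-\epsilon)/2$ of \cite{AB}. We do not remove the logarithms. They come from bounding the local geometry of $\cD$ by its worst case.

The proof rests on one coupling. Let two sources $a,b$ compete for space, as in \cite{HP}, with a delay $\theta$ for $b$, and stop when a half-space $\cH$ is reached. The two territories can be explored adaptively. We may therefore translate the territory of $b$ by one step parallel to $\partial\cH$ and still obtain a Poisson environment. The winning time can increase only if the race was almost tied, and then only slightly. Integrating over $\theta$ shows that $T(a,\cH)-T(b,\cH)$ is at most diffusive in $|a-b|$ (Section \ref{s:two}). Isotropy turns this into $\chi\leq1/3$ (Section \ref{s:tail}). The link between diffusive increments and the exponent $1/3$ is classical; see \cite{KPZ,BCS,AK}. For the lower bound we pull the two territories apart, and show that the fresh strip between them saves more time than the cut loses (Section \ref{s:low}). The criterion \eqref{positive} is proved in the Appendix.

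\subsection{Consequences of Theorem \ref{main}}
In both corollaries we assume \eqref{moment} and $\bF(0)<p_c$, and $\kappa$ is a large constant. Their proofs use the notation and estimates of Sections \ref{s:two} and \ref{s:tail}.

\begin{corollary}
Almost surely, for all large $s$,
\[
B\big((s-s^{1/3}(\log s)^\kappa)/\mu\big)\subseteq\{x:T(0,x)\leq s\}\subseteq B\big((s+s^{1/3}(\log s)^\kappa)/\mu\big).
\]
\end{corollary}
\begin{proof}
Apply Proposition \ref{conc} with $N=2^j$, and the Borel--Cantelli lemma.
\end{proof}

\begin{corollary}
Let $\Xi_n$ be the largest distance from $[0,ne_1]$ of a point on a geodesic from $0$ to $ne_1$. For large $n$ we have $\bE\,\Xi_n\leq n^{2/3}(\log n)^\kappa$. If $d=2$, also $\bE\,\Xi_n\geq n^{2/3}(\log n)^{-\kappa}$.
\end{corollary}
\begin{proof}
By Lemma \ref{straight}(a), $\bP(\Xi_n>Ln^{2/3})\leq e^{-c\ell}$ for every $N\geq n^2$. This gives the upper bound. Now take $N=n^2$ and $5\ell\leq w\leq n$. Let $X$ be the local version of $T_n$ in the $w$-neighborhood of $[0,ne_1]$, truncated to $\mu n\pm Ln^{1/3}$. Its translate by $5we_2$ is an independent copy. Comparing the two by Lemma \ref{straight}(b) gives
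\[
\bV(T_n)\leq Lw+Ln^{2/3}\,\bP(\Xi_n>w).
\]
Take $w=n^{2/3}\ell^{-C}$ with $C$ large, and use \eqref{lower}.
\end{proof}

\section{Moving a source via the competition interface}\label{s:two}

Until the Appendix we assume $\bF(0)<p_c$. The constants $c,C>0$ depend only on $d$ and $\bF$. We use a large parameter $N$ and put
\[
\ell=(\log N)^3.
\]
The letter $L$ denotes a quantity $\ell^C$, where $C$ may change at each occurrence, while $L_0,L_1,\dots$ are fixed quantities of this form. A probability is \emph{negligible} if it is at most $e^{-c\ell}$. The complementary event then holds \emph{with overwhelming probability} (w.o.p.). A union of $N^C$ negligible events is negligible. A \emph{cube} is a set $z+[0,1)^d$ with $z\in\bZ^d$.

\subsection{Regular configurations}
We encode the times by marks. Each vertex $p$ carries an independent uniform variable $U_p$ and an i.i.d.\ sequence $(\tau_{p,j})_{j\geq1}$ with law $\bF$. An edge $\{p,q\}$ with $U_p<U_q$ gets the time $\tau_{p,j}$ if $q$ is the $j$th closest neighbor of $p$. This rule commutes with similarities. The marked process $\omega$ is called the \emph{configuration}. It is \emph{regular} if:
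\begin{itemize}
\item[(R1)] every ball of radius $\ell$ centered in $B(2N^4)$ contains a vertex;
\item[(R2)] $T(x,y)\leq L(1+|x-y|)$ for all $x,y\in B(N^4)$;
\item[(R3)] every path $\gamma$ that meets $B(N^4)$ has diameter at most $C(\ell+t(\gamma))$.
\end{itemize}

\begin{lemma}\label{regular}
The configuration is regular w.o.p. Moreover, whatever the value of $\bF(0)$, the variable $\Omega=\sup_{x,y\in[0,1]^d}T(x,y)$ has all moments, and $\|T(x,y)\|_q\leq C_q(1+|x-y|)$ for $q\geq1$.
\end{lemma}
\begin{proof}
Let $s$ be large. Outside an event of probability $e^{-cs}$, the ball $B(s)$ contains a vertex, $B(3s)$ contains at most $Cs^d$ vertices, and the edges between the latter have times at most $s^{1/\alpha}$. The tiles that meet $[0,1]^d$ then correspond to a connected set of vertices in $B(3s)$, so $\Omega\leq Cs^{d+1/\alpha}$. With the triangle inequality, this gives the moment bounds and (R2). Property (R1) follows from a union bound, and (R3) is proved in the Appendix.
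\end{proof}

By the moment bounds, negligible events contribute negligibly to expectations of passage times and their squares. We shall use this without comment.

Property (R1) plays the role of the full boxes of \cite{P}. In a regular configuration, the tile of a vertex $p\in B(N^4)$ lies within distance $\ell$ of $p$, and the edges at $p$ have length at most $2\ell$. The same holds for its neighbors. This gives \emph{locality}: the tile of $p$, the edges at $p$ and their times are the same in every configuration that agrees with $\omega$ in $B(p,5\ell)$.

The \emph{local version} of a passage time in a set $U\subseteq B(N)$ is obtained by allowing only vertices $p\in U$, and by reading the tile and edges of $p$ from $\omega\cap B(p,5\ell)$. We set it to zero if there is no such path. It depends only on the configuration within $5\ell$ of $U$. It equals the true passage time if $\omega$ is regular and a geodesic stays in $U$.

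\subsection{Exploring two territories}
Fix $a,b\in B(N)$ and $\theta\in\bR$. Put $H(x)=\min\{T(a,x),T(b,x)+\theta\}$ and
\[
\cK_a=\{p\in\cP:T(a,p)\leq T(b,p)+\theta\},\qquad\cK_b=\cP\setminus\cK_a.
\]
By the triangle inequality, a geodesic from $a$ to a vertex of $\cK_a$ stays in $\cK_a$, and likewise for $b$.

\begin{lemma}\label{explore}
There is a procedure that reveals the contents of finitely many cubes, one at a time. It chooses each cube, and labels it $a$ or $b$, using only the contents revealed before. If $\omega$ is regular, then:
\begin{itemize}
\item[(i)] all cubes that meet $B(N^{3/2})$ are labeled;
\item[(ii)] every labeled cube within distance $7\ell$ of $\cK_a$ has label $a$;
\item[(iii)] every cube with label $a$ is within distance $L$ of a vertex $y\in\cK_a\cup\{v(a)\}$ such that $T(a,y)\leq H(y)+L$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose $L_0\geq\ell$ so that (R2) gives $T(x,y)\leq L_0-1$ when $|x-y|\leq2\ell^2$. For an integer $s$, let $S_s$ consist of the vertices with $H\leq s$, the point $a$ if $s\geq-1$, and the point $b$ if $s\geq\theta-1$. Let $A_s$ consist of the vertices of $\cK_a$ with $H\leq s$, and the point $a$ if $s\geq-L_0$.

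The stages run from $s_0=\lfloor\min(0,\theta)\rfloor-1$ to $s_0+\lfloor N^2\rfloor$. At stage $s$ we reveal the new cubes within distance $\ell^2$ of $S_s$. Those within distance $\ell L_0$ of $A_s$ get label $a$, and the others get label $b$.

No vertex has $H\leq s_0$. If $\omega$ is regular, then by (R1) and (R3) every vertex with $H\leq s+1$ is within $C\ell$ of $S_s$. So after stage $s$, Dijkstra's algorithm run from each source finds $S_{s+1}$ and $A_{s+1}$, reading the edges at $p$ from $\omega\cap B(p,5\ell)$. For a general $\omega$ we run the same computation, and stop if it asks for an unrevealed cube. This defines the procedure.

Let $\omega$ be regular. By (R3) all labeled cubes lie in $B(N^3)$, and (R2) gives (i).

Suppose that a cube $Q$, revealed at stage $s$, is within $7\ell$ of $p\in\cK_a$. Some point of $S_s$ is within $2\ell^2$ of $p$, and $H\leq s+1$ on $S_s$. Hence $T(a,p)=H(p)\leq s+L_0$, and in particular $s\geq-L_0$. Follow a geodesic from $p$ towards $a$ until $H\leq s$ or $v(a)$ is reached. By (R3), $p$ is within $CL_0$ of $A_s$. This proves (ii).

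Finally, (iii) is clear unless $Q$ owes its label to the point $a$. In that case $s\geq-L_0$. Since $Q$ was not revealed earlier, a vertex within $\ell$ of $Q$ has $H>s-1$. By (R2) we get $H(v(a))\geq-L$, so $y=v(a)$ works.
\end{proof}

Suppose that each cube, just before it is revealed, is either discarded or assigned a destination cube that has not been assigned before. Translate the contents to their destinations, and fill all other cubes from an independent copy of $\omega$. We call the result $\omega'$ a \emph{rearrangement} of $\omega$, and write $T'$ for its passage times. Then
\begin{equation}\label{samelaw}
\omega'\text{ has the same law as }\omega.
\end{equation}
Indeed, given the first $j$ steps, the content of the next cube has the law of a fresh cube. So stopping after $j$ or after $j+1$ steps gives the same law for $\omega'$.

\subsection{The two-source inequality}
For a closed half-space $\cH$, let $T(x,\cH)$ be the least time from $v(x)$ to a vertex whose tile meets $\cH$. Geodesics to $\cH$ are stopped at the first such vertex. Put $\cH_s=\{x:x_1\geq s\}$. Fix $\cH=\cH_s$ with $0\leq s\leq N$, and for $0\leq r\leq N$ set
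\[
a=0,\qquad b=re_2,\qquad D_r=T(a,\cH)-T(b,\cH).
\]
By reflection, the law of $D_r$ is symmetric. The \emph{cost} of a path from a source to $\cH$ is its time, plus $\theta$ if it starts from the second source. The least cost is
\begin{equation}\label{M}
M=\min\{T(a,\cH),T(b,\cH)+\theta\}=T(a,\cH)-(D_r-\theta)_+.
\end{equation}
A vertex is a \emph{contact} if it is within $7\ell$ of a cube with label $a$.

\begin{lemma}\label{cases}
If $\omega$ is regular, then $M$ is the cost of a geodesic $\gamma$ of one of three types.
\begin{itemize}
\item[(I)] It starts from $a$ and stays in $\cK_a$.
\item[(II)] It starts from $b$ and has no contact.
\item[(III)] It starts from $b$ and has a last contact $z$. In this case $|D_r-\theta|\leq L$, and some $y\in\cK_a\cup\{v(a)\}$ satisfies
\begin{equation}\label{reroute}
|y-z|\leq L,\qquad T(a,y)+T(y,z)+T(z,\cH)\leq M+L.
\end{equation}
\end{itemize}
\end{lemma}
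\begin{proof}
If $D_r\leq\theta$, a geodesic from $a$ to $\cH$ ends in $\cK_a$, so it has type (I). Otherwise let $\gamma$ be a geodesic from $b$ to $\cH$. If it has a last contact $z$, take $y$ from Lemma \ref{explore}(iii). By (R2), $T(a,y)+T(y,z)\leq H(z)+L$, while $H(z)+T(z,\cH)\leq M$. This gives \eqref{reroute}. It follows that $T(a,\cH)\leq M+L$, so $0<D_r-\theta\leq L$.
\end{proof}

\begin{proposition}\label{twosource}
For $1\leq r\leq N$ and all $\theta\in\bR$,
\[
\bE(D_r-\theta)_+\leq\bE(D_{r-1}-\theta)_++L\,\bP(|D_r-\theta|\leq L)+e^{-c\ell}.
\]
\end{proposition}
\begin{proof}
Send a cube $Q$ to itself if its label is $a$, and to $Q-e_2$ if its label is $b$. Discard it if that destination is taken. In the rearrangement $\omega'$ put
\[
M'=\min\{T'(a,\cH),T'(b-e_2,\cH)+\theta\}.
\]
Suppose that $\omega$ and $\omega'$ are regular. All the paths below then lie in $B(LN)$, where every cube is labeled.

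If $Q$ is within $5\ell$ of $\cK_a$, then both $Q$ and $Q+e_2$ have label $a$, so $Q$ keeps its content. By locality, paths in $\cK_a$ survive in $\omega'$ with their tiles and times. In the same way, paths without contacts survive after translation by $-e_2$. Since $\cH-e_2=\cH$, we get $M'\leq M$ for types (I) and (II).

For type (III), we have $T'(a,y)\leq T(a,y)+L$, and the part of $\gamma$ after $z$ survives after translation. Join the two pieces using (R2) for $\omega'$. By \eqref{reroute}, $T'(a,\cH)\leq M+L$. So in all cases
\[
M'\leq M+L\,\one\{|D_r-\theta|\leq L\}.
\]
For arbitrary configurations, $|M'-M|$ is at most the sum of the four passage times involved. Hence the irregular ones contribute at most $e^{-c\ell}$ to the expectation, uniformly in $\theta$. Now use \eqref{samelaw} and \eqref{M}.
\end{proof}

\begin{proposition}\label{diffusive}
For each $0\leq r\leq N$, w.o.p.\ $|D_r|\leq L\sqrt{1+r}$.
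\end{proposition}
\begin{proof}
Fix $L$ at least as large as in Proposition \ref{twosource} and (R2). Put $\lambda=(C_1L\sqrt{1+r})^{-1}$ and $\theta_0=c_1\ell/\lambda$, with $C_1$ large and $c_1$ small. Let $\varphi(u)=\cosh\lambda u$ for $|u|\leq\theta_0$, continued affinely as a $C^1$ function. By symmetry,
\[
f(\rho):=\bE\varphi(D_\rho)=1+2\int_0^{\theta_0}\varphi''(\theta)\,\bE(D_\rho-\theta)_+\,d\theta.
\]
If $|\theta-u|\leq L$, then $\varphi''(\theta)\leq C\lambda^2\varphi(u)$. So Proposition \ref{twosource} gives
\[
f(\rho)\leq f(\rho-1)+CL^2\lambda^2f(\rho)+e^{-c\ell}\qquad(1\leq\rho\leq r).
\]
For $\rho\leq1$ we have $f(\rho)\leq C$, by Lemma \ref{regular} and the bound $\varphi(u)\leq e^{c_1\ell}(1+|u|)$. Iterating gives $f(r)\leq C$. Hence $\bP(|D_r|\geq\theta_0)\leq Ce^{-c_1\ell}$.
\end{proof}

\section{Tail bounds for first-passage times}\label{s:tail}

Write $R(x,y)=T(x,y)-\mu|x-y|$.

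\begin{proposition}\label{conc}
W.o.p., for all $x,y\in B(N)$ and all half-spaces $\cH$ with $\dist(x,\cH)\leq N$,
\begin{equation}\label{good}
\begin{gathered}
|R(x,y)|\leq L(1+|x-y|)^{1/3},\\
|T(x,\cH)-\mu\dist(x,\cH)|\leq L(1+\dist(x,\cH))^{1/3}.
\end{gathered}
\end{equation}
\end{proposition}
\begin{proof}
Since we may replace $N$ by a power of $N$, it suffices to treat points and distances up to $N^{1/3}$. Let $g(s)=\bE T(0,\cH_s)$, $\mu_n=g(n)/n$ and $\Phi_n=An^{1/3}$. Here $A$ is a large power of $\ell$, on which the quantities $L$ in Steps 1--3 do not depend. Put
\[
\pi_n=\sup_{0\leq s\leq n}\bP\big(|T(0,\cH_s)-\mu_ns|>\Phi_n\big).
\]
By (R2), $\pi_1$ is negligible. We show by induction over dyadic $n\leq N^{1/2}$ that
\begin{equation}\label{induction}
\pi_{2n}\leq N^C\pi_n+e^{-c\ell}.
\end{equation}
There are $O(\log N)$ steps and $\ell=(\log N)^3$, so $\pi_n$ stays negligible throughout.

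\emph{Step 1: localization.} Use isotropy, a union bound over a net of polynomial size, and (R2). Outside an event of probability $\pi'=N^C\pi_n+e^{-c\ell}$, the configuration is regular and
\begin{equation}\label{uniform}
|T(x,\cH)-\mu_n\dist(x,\cH)|\leq2\Phi_n\qquad(x\in B(N),\ \dist(x,\cH)\leq n).
\end{equation}
We claim that every geodesic from $0$ to $\cH_s$, $s\leq2n$, then stays within $W=L\sqrt{n\Phi_n}$ of the first axis.

It stays in $B(Ln)$ by (R2) and (R3), which proves the claim if $\Phi_n\geq n/\ell$. Otherwise $n\geq\ell^2$, and (R3) gives $\mu_n\geq c$. By cutting and concatenating geodesics at parallel hyperplanes, \eqref{uniform} extends to $x\in B(N/2)$ and distances up to $5n$, with error $C\Phi_n$. Let $z$ be a vertex of the geodesic. Using a half-space orthogonal to $z$, we get $T(0,z)\geq\mu_n\min(|z|,5n)-C\Phi_n$. This forces $|z|\leq3n$, and then
\[
\mu_n|z|+\mu_n(s-z_1)-C\Phi_n\leq T(0,z)+T(z,\cH_s)\leq\mu_ns+C\Phi_n.
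\]
Thus $|z|-z_1\leq C\Phi_n$ and $|z|^2-z_1^2\leq Cn\Phi_n$, as claimed.

\emph{Step 2: the mean.} Let $s,s'\geq0$ with $s+s'\leq2n$. By Proposition \ref{diffusive}, isotropy and (R2), w.o.p.
\[
|T(z,\cH_{s+s'})-T(se_1,\cH_{s+s'})|\leq L\sqrt W
\]
for all $z$ within $3\ell$ of $\partial\cH_s$ and within $W$ of the axis. Apply this to the end of a geodesic from $0$ to $\cH_s$. Apply it also to the first vertex whose tile meets $\cH_s$ on a geodesic from $0$ to $\cH_{s+s'}$. Taking expectations, we obtain
\[
|g(s+s')-g(s)-g(s')|\leq\Delta:=L\sqrt W.
\]
The function $f(s)=g(s)-\mu_{2n}s$ on $[0,2n]$ is bounded and vanishes at $2n$. It satisfies $2|f(s)|\leq\sup|f|+\Delta$ for $s\leq n$, and $|f(s)|\leq|f(2n-s)|+\Delta$ for $s>n$. Hence $\sup|f|\leq3\Delta$.

\emph{Step 3: concentration.} Let $s\leq2n$, and let $X$ be the local version of $T(0,\cH_s)$ in the part of $B(N)$ within $W$ of the axis. Its translate $X'$ by $5We_2$ is an independent copy. By Step 1 and Proposition \ref{diffusive}, $|X-X'|\leq L\sqrt W$ except with probability $2\pi'+e^{-c\ell}$. A median $m$ of $X$ satisfies $\bP(|X-m|>u)\leq2\bP(|X-X'|>u)$. It follows that $|m-g(s)|\leq L\sqrt W$. By Step 2, except with probability $C\pi'+e^{-c\ell}$,
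\[
|T(0,\cH_s)-\mu_{2n}s|\leq L\sqrt W\leq LA^{1/4}n^{1/3}\leq\Phi_{2n},
\]
provided that $A$ is large. This proves \eqref{induction}.

\emph{Step 4: conclusion.} Step 2 with $N=n^2$ gives $|\mu_{2n}-\mu_n|\leq(\log n)^Cn^{-2/3}$ for large dyadic $n$. So these $\mu_n$ converge to some $\mu'>0$, at a rate of the same form. By \eqref{uniform}, the second bound in \eqref{good} holds with $\mu'$ in place of $\mu$. It implies the corresponding lower bound on $T(x,y)$.

For the upper bound put $\Phi=L(1+|x-y|)^{1/3}$. Suppose that we are at a point $p$ with $C\Phi\leq m=|p-y|\leq|x-y|$. Follow a geodesic to the half-space of points that are closer to $y$ than to $p$. Its end $p'$ satisfies
\[
\mu'|p-p'|-\Phi\leq T(p,p')\leq\mu'm/2+\Phi,\qquad|p'-y|\leq|p-p'|+6\ell.
\]
Hence $|p'-y|\leq m/2+C\Phi$ and $T(p,p')\leq\mu'(|p-y|-|p'-y|)+C\Phi$. Starting from $x$, we come within $C\Phi$ of $y$ after $O(\log N)$ such steps, and we finish with (R2). This proves the first bound in \eqref{good} with $\mu'$. In particular $\mu'=\mu$.
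\end{proof}

We call a configuration \emph{good} if it is regular and satisfies \eqref{good}. Part (a) of the next lemma is the straightness argument of Howard and Newman \cite{HN}.

\begin{lemma}\label{straight}
In a good configuration the following hold for points of $B(N^{2/3})$.
\begin{itemize}
\item[(a)] Let $\gamma$ be a path from $p$ to $q$ with $t(\gamma)\leq T(p,q)+L$. If $y$ precedes $z$ on $\gamma$, the angle between $z-y$ and $q-p$ is at most $L(1+|z-y|)^{-1/3}$.
\item[(b)] $|R(x,y)-R(x',y)|\leq L(1+|x-x'|)^{1/2}$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) If $x,y,z$ lie in this order on $\gamma$, then \eqref{good} gives
\begin{equation}\label{ellipse}
|x-y|+|y-z|\leq|x-z|+L(1+|x-z|)^{1/3}.
\end{equation}
So $y$ is within $L(1+|x-z|)^{2/3}$ of $[x,z]$.

We may assume that $\rho=|z-y|$ exceeds a large power of $\ell$. Suppose first that $y=p$. Put $z_0=z$. For $i\geq1$ let $z_i$ be the first vertex after $z$ at distance at least $2^i\rho$ from $p$, and end the sequence with $q$. By \eqref{ellipse}, the angle between $z_i-p$ and $z_{i+1}-p$ is at most $L(2^i\rho)^{-1/3}$. Summing proves this case. In general, apply it to the subpath from $y$ and to the reversed path, noting that $|q-y|\geq\rho/2$ by \eqref{ellipse}.

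(b) Put $w=1+|x-x'|$. If $|x-y|\leq\ell^2w^{3/2}$, use \eqref{good}. Otherwise take a vertex $z$ on a geodesic from $x$ to $y$ with $\ell w^{3/2}\leq|z-x|\leq3\ell w^{3/2}$. Then
\[
T(x',y)-T(x,y)\leq T(x',z)-T(x,z)\leq\mu(|x'-z|-|x-z|)+L\sqrt w.
\]
By (a), the gradient of $u\mapsto|u-z|-|u-y|$ has norm at most $Lw^{-1/2}$ on $[x,x']$. Hence $R(x',y)-R(x,y)\leq L\sqrt w$. Now exchange $x$ and $x'$.
\end{proof}

\section{Opening a strip and the proof of the main result}\label{s:low}

Except in the first two paragraphs of Section \ref{s:proof}, we now take $d=2$ and
\[
N=n^{10},\qquad\bar n=n^5,\qquad\cH=\cH_{\bar n},\qquad V(r)=\bE D_r^2,
\]
with $n$ large. As before, $a=0$ and $b=re_2$. Our aim is the following counterpart of Proposition \ref{diffusive}.

\begin{proposition}\label{growth}
There is a positive integer $k\leq(\log n)^C$ such that $V(r+k)\geq V(r)+1$ for all $\sqrt n\leq r\leq n$.
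\end{proposition}

\subsection{Flat paths}
Consider a path from $se_2$, $0\leq s\leq2n$, to $\cH$, with time at most $T(se_2,\cH)+L$. In a good configuration it ends within $L\bar n^{2/3}$ of $\bar ne_1$, by \eqref{good}. By Lemma \ref{straight}(a) it is therefore \emph{flat}, meaning that
\begin{equation}\label{flat}
z_1\geq y_1-L,\qquad|z_2-y_2|\leq L(1+|z_1-y_1|)^{2/3}\qquad\text{whenever $y$ precedes $z$.}
\end{equation}

Planarity is used through the following fact. Suppose that two paths both meet each of two vertical lines, and that the first lies below the second on one line and above it on the other. Then they \emph{cross}, that is, they share a vertex.

\begin{lemma}\label{meet}
There is a constant $C_0$ such that, for $\sqrt n\leq r\leq2n$, the following event $\cN_r$ has probability at least $1/2$: some geodesic from $b$ to $\cH$ ends at a vertex $x$ with $T(a,x)\leq T(a,\cH)+C_0$.
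\end{lemma}
\begin{proof}
Let $\cH^+$ be $\cH$ rotated about $0$ by the angle $\phi=\bar n^{-1/4}$. In a good configuration, take geodesics from $a$ to $\cH^+$ and from $b$ to $\cH$, and let $x$ be the end of the second. By \eqref{flat} and its rotated version, the first is below the second at abscissa $r$, and above it at abscissa $\bar n/2$. Exchanging their ends at a crossing gives
\[
0\leq T(a,x)-T(a,\cH)\leq T(a,\cH^+)-T(b,\cH^+)-D_r.
\]
The right side has mean $g(\bar n)-g(\bar n-r\sin\phi)$. This is at most $\bE\Omega$, because $r\phi\leq1$. Apply Markov's inequality.
\end{proof}

\subsection{Local moves}
We need a cheap way to speed up a geodesic that runs through fresh environment. We either straighten a bend by two rotations, or stretch a thin rectangle. The tension between bending and thinness is familiar from \cite{LNP}, and small dilations are used for fluctuation lower bounds in \cite{Ch}.

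Given $\lambda$ and $W$, divide the plane into a grid of \emph{cells} of width $\lambda$ and height $W$. The \emph{block} of a cell is the concentric rectangle of width $2\lambda$ and height $8W$. A \emph{move} at a cell is a Markov kernel $\sigma\mapsto\sigma^*$ on configurations that reads and changes only the block. We require that it map the Poisson law in the block to a law with density in $(0,3]$ with respect to it.

Below, $K$ is a large constant. Until the end of the proof of Proposition \ref{growth}, \emph{the exponents hidden in $L$ do not depend on $K$}.

\begin{lemma}\label{moves}
There is an absolute constant $\epsilon_0>0$ with the following property. If $K$ and then $n$ are large, there are numbers $\lambda,W,J,\Gamma$ with
\[
\ell^{K/2}\leq\lambda\leq\ell^{2K},\quad\lambda^{3/5}\leq W\leq L\lambda^{2/3},\quad1\leq J\leq\lambda,\quad\Gamma^2/J\geq\lambda^{1/3+\epsilon_0},
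\]
a family of at most $J$ moves at each cell, and a set $\cE$ of good configurations of overwhelming probability, such that the following holds.

Let $\sigma\in\cE$. Let $\gamma$ be a geodesic from $se_2$, $0\leq s\leq2n$, to a vertex whose tile meets $\cH$, with $t(\gamma)\leq T(se_2,\cH)+C_0$. Suppose that $\gamma$ visits a cell contained in $\{5\lambda\leq x_1\leq\bar n-5\lambda\}$. Then for one of the moves at this cell, almost every good outcome $\sigma^*$ contains a path that has the same end tiles as $\gamma$, stays within distance $CW$ of $\gamma$, and has time at most $t(\gamma)-3\Gamma$.
\end{lemma}
\begin{proof}
Put $m_0=\ell^K$, $\delta=1/200$ and $\zeta=\delta/20$. Since $K$ is large, each $L$ is smaller than any fixed positive power of $m_0$ that occurs below. The set $\cE$ will be the intersection of the good event with the w.o.p.\ events found in the proof.

We begin with a remark on independence. Suppose that $y-x$ makes an angle at most $\pi/4$ with $e_1$. By Lemma \ref{straight}(a), geodesics from $x$ to $y$ stay w.o.p.\ within $L(1+|x-y|)^{2/3}$ of $[x,y]$, with abscissas in $[x_1-L,y_1+L]$. So $R(x,y)$ agrees w.o.p.\ with a variable that depends only on such a region and is bounded by $L(1+|x-y|)^{1/3}$. Whenever we use independence, we mean these local versions.

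\emph{The form of the moves.} We shall choose $W$ so that
\begin{equation}\label{height}
|y_2-z_2|\leq W\quad\text{for }y,z\in\gamma\text{ with }|y_1-z_1|\leq3\lambda.
\end{equation}
Use coordinates centered at the cell, and put $h=\lambda^{1/2}$. A move has two or three \emph{cuts}, which are abscissas in $[-\lambda,\lambda]$. For consecutive cuts $s<s'$, the content of $[s+h,s'-h]\times[-3W,3W]$ is carried by a similarity. It displaces points by less than $h$ horizontally and less than $W$ vertically. The rest of the block between the first and last cuts is resampled.

At each cut $s$, let $p$ and $q$ be the first vertices of $\gamma$ with abscissas at least $s-2h$ and $s+2h$, and delete the part of $\gamma$ between them. By \eqref{flat}, \eqref{height} and locality, the remaining pieces reappear in $\sigma^*$ with the same times. The first and last pieces are not moved.

Let $p^*,q^*$ be the new positions of $p,q$, and put $\Delta=(q^*-q)-(p^*-p)$. We shall always have $|\Delta|\leq h^{2/3}$. By \eqref{flat}, $q-p=(4h+O(\ell),O(Lh^{2/3}))$. Join $p^*$ to $q^*$ by a geodesic of $\sigma^*$, which has diameter $O(h)$ if $\sigma^*$ is good. By \eqref{good} for both configurations, this cut changes the total time by
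\begin{equation}\label{gap}
\mu\Delta_1+O(L\lambda^{1/6}).
\end{equation}

We distinguish two cases according to the size of $\Upsilon(s)=\bE R(0,se_1)$. Note that $0\leq\Upsilon(s)\leq L(1+s)^{1/3}$.

\emph{Case 1: $\Upsilon(m)\geq m_0^{1/3-\delta}$ for some $m\leq m_0$.} Then $m\geq m_0^{1-3\delta}/L$. Put
\[
j=\lceil m_0^{3\delta}\rceil,\quad\lambda=jm,\quad W=L\lambda^{2/3},\quad J=2j,\quad\Gamma=m_0^{1/3-20\delta}.
\]
Property \eqref{height} follows from \eqref{flat}. Also $\Gamma^2/J\geq cm_0^{2/3-43\delta}$, while $\lambda^{1/3}\leq Cm_0^{1/3+\delta}$.

Apply Hoeffding's inequality separately to even and odd $i$. W.o.p., for all $q\in\bZ^2\cap B(2\bar n)$ and all $u$ in an $N^{-1}$-net of unit vectors,
\begin{equation}\label{line}
\sum_{i=1}^jR(q+(i-1)mu,q+imu)\geq m_0^{1/3+2\delta}-Lm_0^{1/3+3\delta/2}.
\end{equation}
For $0\leq i\leq j$, let $p^i$ be the first vertex of $\gamma$ with abscissa at least $im$, and let $y_i$ be its ordinate. We claim that
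\begin{equation}\label{bend}
|2y_i-y_{i-1}-y_{i+1}|\geq m_0^{2/3-9\delta}\quad\text{for some }0<i<j.
\end{equation}
If not, the $p^i$ lie within $Cw$ of the points $(im,y_0+i(y_1-y_0))$, where $w=m_0^{2/3-3\delta}$. By \eqref{flat} these points have spacing $m+O(Lm^{1/3})$. So the $p^i$ lie within $Cw$ of points $q+imu$ as in \eqref{line}. Since $\gamma$ is a geodesic, Lemma \ref{straight}(b) gives
\[
R(p^0,p^j)\geq\sum_{i=1}^jR(p^{i-1},p^i)\geq m_0^{1/3+2\delta}-Lm_0^{1/3+3\delta/2}.
\]
This contradicts the bound $Lm_0^{1/3+\delta}$ from \eqref{good}, and \eqref{bend} follows.

The moves are indexed by $0<i<j$ and $\beta=\pm m_0^{-1/3-10\delta}$. The cuts are $(i-1)m$, $im$ and $(i+1)m$. Rotate the left rectangle by $\beta$ about $((i-1)m,0)$, and the right one by $-\beta$ about $((i+1)m,0)$. These moves preserve the Poisson law. At each cut $|\Delta|\leq C(|\beta|W+\beta^2m)\leq h^{2/3}$. Up to errors $O(1+\beta^2m)$, the three values of $\Delta_1$ are
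\[
-\beta y_{i-1},\qquad2\beta y_i,\qquad-\beta y_{i+1}.
\]
Take $i$ from \eqref{bend}, and the sign of $\beta$ that makes their sum negative. By \eqref{gap}, the time saved is at least $\mu m_0^{1/3-19\delta}-Cm_0^{1/3-20\delta}-L\lambda^{1/6}\geq3\Gamma$.

\emph{Case 2: $\Upsilon(s)\leq m_0^{1/3-\delta}$ for all $s\leq m_0$.} Put $m=m_0^{1-\delta}$. We first show that
\begin{equation}\label{typical}
\bE|R(0,me_1)|\leq m^{1/3-\delta/2}.
\end{equation}
Let $p^\pm=(m_0/3,\pm L_1m^{2/3})$ and $q^\pm=p^\pm+me_1$. Put
\[
X^\pm=R(p^\pm,q^\pm),\qquad Y^\pm=R(0,p^\pm-L_1e_1)+R(q^\pm+L_1e_1,m_0e_1).
\]
If $L_1$ is large, then $X^+$, $X^-$ and the pair $(Y^+,Y^-)$ are independent. For both signs, w.o.p.\ $R(0,m_0e_1)\leq X^\pm+Y^\pm+Lm^{4/3}/m_0$. Choose the sign with the smaller $X^\pm$, and take expectations:
\[
0\leq3m_0^{1/3-\delta}-\tfrac12\bE|X^+-X^-|+Lm_0^{1/3-4\delta/3}.
\]
Since $\bE|X^+|\leq|\bE X^+|+\bE|X^+-X^-|$, this gives \eqref{typical}.

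Next we show that, w.o.p.,
\begin{equation}\label{better}
|R(x,y)|\leq Lm^{1/3}\quad\text{for all }x,y\in B(2\bar n)\text{ with }|x-y|\leq m^{1+\zeta}.
\end{equation}
By isotropy and (R2), we may fix $x=0$ and $y=se_1$. Along a line $R$ is subadditive, so by \eqref{good} we may take $s=jm$ with an integer $j\leq2m^\zeta$.

On each line $\{x_1=im\}$, mark the points whose ordinates are multiples of $m^{2/3-2\zeta}$ in $[-m^{2/3+\zeta},m^{2/3+\zeta}]$. Let $Z_i$ be the maximum of $|R|$ over pairs of marked points on lines $i-1$ and $i$. There are at most $Cm^{6\zeta}$ such pairs, at distances $m+O(m^{1/3+2\zeta})$. By \eqref{typical} and Lemma \ref{straight}(b),
\[
\sum_{i\leq j}\bE Z_i\leq Cm^{1/3-\delta/2+7\zeta}\leq m^{1/3}.
\]
The $Z_i$ are bounded by $Lm^{1/3}$, and those of equal parity are independent. By Chernoff's bound, $\sum Z_i\leq Lm^{1/3}$ w.o.p. Clearly $R(0,jme_1)\leq\sum Z_i$. A geodesic from $0$ to $jme_1$ crosses each line within $m^{2/3-2\zeta}$ of a marked point. So Lemma \ref{straight}(b) gives $R(0,jme_1)\geq-\sum Z_i-Ljm^{1/3-\zeta}$. This proves \eqref{better}.

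Consider a subpath of $\gamma$ whose ends are at a distance between $m^{1+\zeta}/4$ and $m^{1+\zeta}/2$. By \eqref{better} it stays within $Lm^{2/3+\zeta/2}$ of its chord. By \eqref{flat} the chord has slope at most $Lm^{-(1+\zeta)/3}$. Hence \eqref{height} holds with
\[
\lambda=m^{1+5\zeta/6},\qquad W=Lm^{2/3+\zeta/2}.
\]
We take $J=1$ and $\Gamma=\lambda^{1/6}m^{\zeta/40}$.

The single move has cuts $\pm\lambda$. It dilates the rectangle $S$ between them by the factor $1+\epsilon$, where $\epsilon=\ell^{-2}(\lambda W)^{-1/2}$. We do this only if the number $\#S$ of vertices in $S$ is within $\ell|S|^{1/2}$ of the area $|S|$, which holds w.o.p.\ for all cells in $B(N)$. Otherwise we resample the block. On the first event the density of the dilated process is $(1+\epsilon)^{-2\#S}e^{(2\epsilon+\epsilon^2)|S|}\leq2$, so this kernel is a move.

At each cut $|\Delta|\leq2\epsilon\lambda\leq h^{2/3}$ and $\Delta_1\leq-\epsilon\lambda/2$. Since $\epsilon\lambda\geq\lambda^{1/6}m^{\zeta/36}/L$, the time saved is at least $3\Gamma$ by \eqref{gap}.
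\end{proof}

\subsection{Proof of Proposition \ref{growth}}
Take $\lambda,W,J,\Gamma$ from Lemma \ref{moves}. With $L_2$ large, put
\[
\Lambda=10\ell\lambda,\qquad k=\lceil L_2\lambda^{2/3}\rceil,\qquad b'=b+ke_2,\qquad\Pi=[-\Lambda,\Lambda]\times[-k/4,k/4].
\]
The region
\[
\cC=\{x:-r\leq x_1\leq2\bar n,\ |x_2|\leq(2r+x_1)^{3/4}\}
\]
contains the $7\ell$-neighborhood of every flat path from $0$ to $\cH$.

Fix $\theta$ and run the exploration of Lemma \ref{explore}. A cube with label $a$ contained in $a+\cC$ is sent to itself. A cube with label $b$ contained in $b+\cC$ is translated by $ke_2$. All other cubes are discarded, and so is any cube whose destination is taken. In the rearrangement $\omega'$ put
\[
D'=T'(a,\cH)-T'(b',\cH),\qquad M'=\min\{T'(a,\cH),T'(b',\cH)+\theta\}.
\]
A centered variable $D$ satisfies $\int[\bE(D-\theta)_+-(-\theta)_+]\,d\theta=\frac12\bE D^2$. So by \eqref{samelaw} and \eqref{M},
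\begin{equation}\label{identity}
\tfrac12\big(V(r+k)-V(r)\big)=\int_{-N}^N\bE(M-M')\,d\theta+o(1).
\end{equation}
The values $|\theta|>N$ contribute $o(1)$ because w.o.p.\ $|D_r|,|D'|\leq Ln$.

\emph{Step 1: the two sides are pulled apart.} Let $U_a$ be the union of $\{a\}$ and the cubes with label $a$ contained in $a+\cC$. Define $U_b$ likewise, and put $U_b'=U_b+ke_2$. We claim that, if $\omega$ is good,
\begin{equation}\label{apart}
\overline{U_a}+\Pi\quad\text{and}\quad\overline{U_b'}+\Pi\quad\text{are disjoint.}
\end{equation}
Since $L_2$ is large, it suffices to show that $y_2\leq z_2+L\Lambda^{2/3}$ whenever $y\in U_a$, $z\in U_b$ and $|y_1-z_1|\leq3\Lambda$.

If $y_1\leq r$, this follows from the shape of $\cC$. Otherwise, by Lemma \ref{explore}, we may move $y$ and $z$ by at most $L$ and assume that $y\in\cK_a$ and $z\in\cK_b$. Geodesics from $a$ to $y$ and from $b$ to $z$ are then disjoint. Their chords have slopes $O(r^{-1/4})$. By Lemma \ref{straight}(a), the first lies below the second at abscissa $r/2$. At abscissa $\min(y_1,z_1)$, their ordinates are within $L\Lambda^{2/3}$ of $y_2$ and $z_2$. As they do not cross, the claim follows.

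In particular, if $\omega$ is good, no cube finds its destination taken.

\emph{Step 2: the loss.} We claim that, if $\omega$ and $\omega'$ are good,
\begin{equation}\label{loss}
M'\leq M+L\sqrt k\;\one\{|D_r-\theta|\leq L\}.
\end{equation}
Take $\gamma$ from Lemma \ref{cases}. It is flat. If it has type (I) it survives in $\omega'$, and if it has type (II) it survives after translation. In both cases $M'\leq M$.

For type (III), follow geodesics from $a$ to $y$ and from $y$ to $z$, and then $\gamma$. By \eqref{reroute} this path is flat. Since $z$ lies on flat paths from both $a$ and $b$, we have $z_1\geq r$, and so $y\in\cK_a$. Hence the part up to $y$ survives in $\omega'$, and the part after $z$ survives after translation.

Take a vertex $p$ on the first part with $p_1=z_1-k^{3/2}+O(\ell)$. By \eqref{flat}, $|z_2-p_2|\leq Lk$, so $|z+ke_2-p|\leq|z-p|+L\sqrt k$. Then \eqref{good} gives $T'(p,z+ke_2)\leq T(p,z)+L\sqrt k$. Therefore
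\[
M'\leq T(a,p)+T(p,z)+T(z,\cH)+L\sqrt k\leq M+L\sqrt k,
\]
which proves \eqref{loss}.

\emph{Step 3: a near tie sends a path through the strip.} Condition on a good $\omega$. Then $M$ is fixed, and $\omega'$ is Poisson outside $U_a\cup U_b'$.

A cell has depth zero if it meets $U_a\cup U_b'$ or is not contained in $[0,\bar n]\times[-\bar n,\bar n]$. In general, the \emph{depth} of a cell is the minimum of $\ell$ and its sup-norm distance in the grid from the cells of depth zero. Its \emph{weight} is $2^{\rm depth}$. If the depth is at least $10$, the block is disjoint from $U_a\cup U_b'$. Define
\[
\cG=\{M'\leq M-\Gamma\},\qquad
\cA=\{\omega'\in\cE\cap\cN_{r+k},\ |D'-\theta|\leq\Gamma,\ M'\leq M\}\setminus\cG.
\]
On $\cA$, consider geodesics from $a$ and from $b'$ to the vertex $x$ of Lemma \ref{meet}. Both are flat and have cost at most $M+2\Gamma$. Their union is connected and meets both sets in \eqref{apart}, so it has a point $p$ in neither. Thus $p+\Pi$ is disjoint from $U_a\cup U_b'$.

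By \eqref{flat} we have $\Lambda<p_1\leq\bar n+L$, since a smaller abscissa would put $p$ in $a+\Pi$ or $b'+\Pi$. As $L_2$ is large, the geodesic that contains $p$ visits a cell of depth $\ell$ at abscissa $p_1-\Lambda/2$. Choose such a geodesic measurably. Call it $\gamma(\omega')$, and let $Z(\omega')\geq2^\ell$ be the total weight of the cells that it visits.

\emph{Step 4: the gain.} We use a modification argument in the spirit of \cite{BK}, still conditionally on $\omega$. For a move $\phi$, let $w_\phi$ be the weight of its cell. On $\cA$, for each cell of depth at least $10$ visited by $\gamma(\omega')$, choose a move $\phi$ as in Lemma \ref{moves}, and put $\pi_\phi(\omega')=w_\phi/Z(\omega')$. In all other cases put $\pi_\phi(\omega')=0$. The visited cells of depth less than $10$ have total weight at most $N^C$. Hence $\sum_\phi\pi_\phi\geq1/2$ on $\cA$.

Let $\omega^\phi$ be obtained from $\omega'$ by the reversal of $\phi$, that is, by the conditional law of the input of the move given that its output is $\omega'$. It agrees with $\omega'$ outside the block of $\phi$. The density bound in the definition of a move gives $\bE\pi_\phi(\omega')\leq3\,\bE\pi_\phi(\omega^\phi)$. Thus
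\begin{equation}\label{transport}
\bP(\cA\mid\omega)\leq6\,\bE\Big[\sum_\phi\pi_\phi(\omega^\phi)\Bigm|\omega\Big].
\end{equation}

Suppose that $\omega'$ is good, and let $Y=\{\phi:\pi_\phi(\omega^\phi)>0\}$. Fix $\phi\in Y$. By Lemma \ref{moves}, $\omega'$ contains a path of cost at most $M-\Gamma$ that stays within $CW$ of $\gamma(\omega^\phi)$. In particular $\cG$ occurs.

This path comes within $5\ell$ of the block of every $\psi\in Y$. Otherwise, by locality, it would be present in $\omega^\psi$, whereas $\omega^\psi\notin\cG$. So the cell of each $\psi\in Y$ is at bounded grid distance from a cell visited by $\gamma(\omega^\phi)$. Adjacent cells have weights within a factor $2$, and each cell has at most $J$ moves. It follows that
\[
\sum_{\psi\in Y}w_\psi\leq CJ\,Z(\omega^\phi)\qquad\text{for every }\phi\in Y.
\]
Hence $\sum_\phi\pi_\phi(\omega^\phi)\leq CJ\,\one_\cG$ when $\omega'$ is good. The sum is always at most $N^C$.

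Insert these bounds in \eqref{transport}, average over $\omega$, and use \eqref{loss} for the event $M'>M$. We obtain
\[
\bP\big(\omega'\in\cN_{r+k},\ |D'-\theta|\leq\Gamma\big)\leq CJ\,\bP(\cG)+\bP(|D_r-\theta|\leq L)+e^{-c\ell}.
\]
The law of $\omega'$ does not depend on $\theta$. By Lemma \ref{meet}, the integral of the left side over $|\theta|\leq N$ is therefore at least $\Gamma-o(1)$. The second term on the right has integral at most $2L$, which is much smaller than $\Gamma$. Thus $\int_{-N}^N\bP(\cG)\,d\theta\geq c\Gamma/J$. With \eqref{identity} and \eqref{loss}, this gives
\[
V(r+k)-V(r)\geq c\Gamma^2/J-L\sqrt k\geq c\lambda^{1/3+\epsilon_0}-L\lambda^{1/3}.
\]
Since $\lambda\geq\ell^{K/2}$, the right side is at least $1$ when $K$ is large. We fix such a $K$.\qed

\subsection{Proof of Theorem \ref{main}}\label{s:proof}
The criterion \eqref{positive} is proved in the Appendix.

Let $d\geq2$. By Proposition \ref{conc}, $\bP(|T_n-\mu n|\geq\ell^Cn^{1/3})\leq e^{-c\ell}$ for every $N\geq2n$. Given $x\geq(\log n)^\kappa$ with $\kappa$ large, choose $N$ so that $\ell^C=x$. This proves \eqref{tail}. Integrating it and increasing $\kappa$ gives \eqref{upper}.

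Now let $d=2$, and return to the notation of this section. Take $r=n^{2/3}\ell^{-K'}$. Proposition \ref{growth} gives $V(r)\geq r/(2k)$. Let $y$ be the point with $|y|=n$, $y_1>0$ and $y_2=L_3n^{2/3}$, where $L_3$ is large and does not depend on $K'$.

In a good configuration, a geodesic from $a$ to $y$ lies below a geodesic from $b$ to $\cH$ at abscissa $r$, and above it at abscissa $n/2$. They cross, so
\[
D_r\leq T(a,y)-T(b,y).
\]
The variable $T(a,y)$ has the law of $T_n$. Since $\big||y-b|-n\big|\leq CL_3rn^{-1/3}$, Lemma \ref{regular} shows that $T(b,y)$ is within $CL_3rn^{-1/3}$, in root mean square, of a variable with that law. As $D_r$ is symmetric,
\[
\sqrt{r/(4k)}\leq\|(D_r)_+\|_2\leq2\sqrt{\bV(T_n)}+CL_3rn^{-1/3}.
\]
The left side is $n^{1/3}\ell^{-K'/2}/(2\sqrt k)$, and the last term is $CL_3n^{1/3}\ell^{-K'}$. Taking $K'$ large proves \eqref{lower}.\qed

\section{Appendix}

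Here we prove \eqref{positive} and (R3). From the previous sections we use only the moment bounds of Lemma \ref{regular}.

We need the OSSS inequality \cite{OSSS}, in the form stated in \cite[Section 2.3]{DRT}. Let $f$ be a $\{0,1\}$-valued function of countably many independent coordinates, determined by an adaptive algorithm that terminates almost surely. Then
\[
\bV(f)\leq\sum_i\delta_i\,{\rm Inf}_i.
\]
Here $\delta_i$ is the probability that coordinate $i$ is revealed, and ${\rm Inf}_i$ is the probability that resampling it changes $f$.

We follow the approach of Duminil-Copin, Raoufi and Tassion \cite{DRT} to site percolation, and finish with an iteration like Menshikov's \cite{Me}. For bond percolation, adding a point has no monotone effect. We deal with this by scaling.

\begin{lemma}\label{sharp}
Consider bond percolation on $\cD$ with parameter $p<p_c$. The probability that an open path joins $B(m)$ to the complement of $B(3m)$ tends to zero along a sequence $m\to\infty$.
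\end{lemma}
\begin{proof}
We may assume $p>0$. Fix $p_1\in(p,p_c)$. All constants are uniform over parameters in $[p,p_1]$. Let $f=f_n$ be the indicator that some tile of the open cluster of $v(0)$ meets $\{|x|\geq n\}$, and put $\vartheta_n=\bE f_n$. For $1\leq\rho\leq m$ we have
\begin{equation}\label{arm}
\bP\big(\text{the cluster of some vertex of $B(\rho)$ has a tile leaving $B(3m)$}\big)\leq C\rho^d\sqrt{\vartheta_m}.
\end{equation}
To see this, let $s=\vartheta_m^{1/(2d)}$. Except with probability $C\rho^ds^d$, the tile of each vertex $q\in B(\rho)$ contains $B(q,s)$. On the event in \eqref{arm}, the translate of $f_m$ then equals $1$ on a subset of $B(\rho+1)$ of volume $cs^d$. By Markov's inequality, this has probability at most $C\rho^d\vartheta_ms^{-d}$.

\emph{Influences.} Let $\nabla_yf$ be the change in $f$ when a vertex is added at $y$, with independent states on its edges. The function $f$ depends only on the tiles that meet the closed ball of radius $n$. These are determined within a random radius that has exponential tails. So Russo's formula and its Poisson analogue \cite[Chapter 19]{LP} apply. The latter says that $\int\bE\nabla_yf\,dy$ is the derivative of $\vartheta_n$ in the intensity. By scaling, raising the intensity is the same as raising $n$, so this derivative is at most zero. Hence
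\[
\int\bE|\nabla_yf|\,dy\leq2\int\bP(\nabla_yf=-1)\,dy.
\]

Suppose that $f=1$ before $y$ is added, and choose an open path that shows this. Adding $y$ changes only the tiles of its neighbors, and what they lose goes to the tile of $y$. So if $f$ drops to zero, it is restored by opening the edges from $y$ to its first and last neighbors on the path. Given everything except the states of these edges, one of them is then pivotal with probability at least $c$. The Mecke formula \cite[Chapter 4]{LP} and Russo's formula give
\begin{equation}\label{influence}
\int\bE|\nabla_yf|\,dy\leq C\,\bE\#\{\text{pivotal edges}\}=C\vartheta_n',
\end{equation}
where the prime denotes the derivative in the percolation parameter.

As coordinates we take the list of points in each cube $Q$, in random order, and a Bernoulli variable for each pair of indices $(Q,i),(Q',i')$. The Bernoulli variables have total influence at most $\vartheta_n'$. The influence of $Q$ is at most twice the probability that emptying $Q$ changes $f$. Add its $\#Q$ points back one at a time, and note that $\bP(\#Q>i)\leq2\bP(\#Q=i)$. This gives ${\rm Inf}_Q\leq4\int_Q\bE|\nabla_yf|\,dy$. By \eqref{influence}, the sum of all influences is at most $C\vartheta_n'$.

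\emph{The algorithm.} Let $u$ be small. Suppose that $m\geq1/u$ and $\vartheta_m\leq u^3$, and put $n=m/u$ and $\rho=u^{-1/(2d)}$. To \emph{settle} a cube is to reveal cubes in order of distance from it, until all tiles that meet it are determined.

For $s\in(0,n)$, first settle the cubes that meet the sphere $\{|x|=s\}$. Then explore the open clusters of the vertices whose tiles meet this sphere, settling the cube of each vertex found. This determines $f$, and it terminates because the clusters are finite.

If $Q$ is revealed while settling a cube at distance $\rho'\geq\rho$, then a tile that meets the latter cube has diameter at least $c\rho'$. The probability of this is at most $Ce^{-c\rho}$. If $Q$ is revealed in any other way, then it is within $10m$ of the sphere, or the event in \eqref{arm}, with radius $2\rho$, occurs around $Q$. A Bernoulli variable is revealed only after both of its cubes. So for every coordinate, the average of $\delta_i$ over $s$ is at most
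\[
C\big(m/n+e^{-c\rho}+\rho^du^{3/2}\big)\leq Cu.
\]
The OSSS inequality yields $\vartheta_n\leq Cu\,\vartheta_n'$. The hypothesis $\vartheta_m\leq u^3$ persists when the parameter decreases. Hence, for $p+\sqrt u\leq q\leq p_1$,
\[
\vartheta_m(q)\leq u^3\quad\Longrightarrow\quad\vartheta_{m/u}(q-\sqrt u)\leq e^{-c/\sqrt u}\leq u^6.
\]

Choose $u_0$ small, and then $m_0\geq1/u_0$ with $\vartheta_{m_0}(p_1)\leq u_0^3$. Iterate with $u_{i+1}=u_i^2$ and $m_{i+1}=m_i/u_i$. The product $m_iu_i$ is constant, and $\sum\sqrt{u_i}<p_1-p$. We get $\vartheta_{m_i}(p)\leq\exp(-c'm_i^{1/4})$ for some $c'>0$. Now apply \eqref{arm} with $\rho=m=m_i$.
\end{proof}

\subsection{Proof of \eqref{positive} and (R3)}
Fix a scale $\rho$ and put $m=3d\rho$. Call $z\in\bZ^d$ \emph{bad} if some ball of radius $\rho$ centered in $B(\rho z,7m)$ contains no vertex, or if an open path joins $B(\rho z,m)$ to the complement of $B(\rho z,3m)$. These events have a range of dependence that is bounded in terms of $d$.

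By the usual Peierls count, there is $\eta=\eta(d)>0$ with the following property. If
\begin{equation}\label{criterion}
\bP(0\text{ is bad})<\eta,
\end{equation}
then, except with probability $e^{-j}$, at most half of the sites are bad in every finite $*$-connected set of at least $j$ sites that contains $0$.

Suppose that $z$ is not bad. A path of diameter more than $10m$ that meets the box $\rho z+[0,\rho)^d$ then has a closed edge within $4m$ of $\rho z$. So under \eqref{criterion}, except with probability $e^{-j}$,
\begin{equation}\label{closed}
\begin{gathered}
\text{every path that meets $[0,\rho)^d$ and has diameter $s\geq C\rho j$}\\
\text{contains at least $cs/\rho$ closed edges.}
\end{gathered}
\end{equation}
In particular there is no infinite open cluster. Since \eqref{criterion} holds for large $\rho$ and small $p$, we have $p_c>0$.

Suppose that $\bF(0)<p_c$. Choose $\epsilon>0$ with $\bF(\epsilon)<p_c$, and call $e$ open if $\tau_e\leq\epsilon$. By Lemma \ref{sharp}, \eqref{criterion} holds for some $\rho$. Then \eqref{closed} with $j=\lceil\ell\rceil$ and a union bound show that (R3) holds w.o.p. This also gives $\mu>0$.

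Conversely, suppose that $\mu>0$, so that $\bF(0)<1$, and call $e$ open if $\tau_e=0$. Let $\Omega_j=\sup\{T(0,x):x\in[0,2^j]^d\}$. Dividing this box into $2^d$ smaller ones gives
\[
\|\Omega_j\|_{2d}\leq C2^j+\sqrt2\,\|\Omega_{j-1}\|_{2d},
\]
so $\|\Omega_j\|_{2d}\leq C2^j$. Cover $B(4m)$ by $C\epsilon^{-d}$ dyadic boxes of side comparable to $\epsilon m$. The largest passage time between two points of the same box has expectation at most $C\sqrt\epsilon\,m$.

As $m\to\infty$, with probability tending to one, any two corners of these boxes at distance at least $m$ have passage time at least $\mu m/2$. If $0$ is bad and there is no empty ball, then two vertices of $B(4m)$ at distance at least $2m$ have passage time zero. Therefore $\limsup_{\rho\to\infty}\bP(0\text{ is bad})\leq C\sqrt\epsilon/\mu$ for every small $\epsilon$.

So \eqref{criterion} holds for some $\rho$ at the parameter $\bF(0)$. By continuity it also holds at some larger parameter, where there is then no infinite cluster. Hence $\bF(0)<p_c$.\qed

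\begin{thebibliography}{99}

\bibitem{AK} I. Alevy and A. Krishnan, Negative correlation of adjacent Busemann increments, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 58 (2022).

\bibitem{AB} S. Armstrong and A. Bou-Rabee, Fluctuation bounds for rotationally invariant first-passage percolation, arXiv:2610.42124.

\bibitem{BDJ} J. Baik, P. Deift and K. Johansson, On the distribution of the length of the longest increasing subsequence of random permutations, \emph{J. Amer. Math. Soc.} 12 (1999).

\bibitem{BCS} M. Bal\'azs, E. Cator and T. Sepp\"al\"ainen, Cube root fluctuations for the corner growth model associated to the exclusion process, \emph{Electron. J. Probab.} 11 (2006).

\bibitem{BSS23} R. Basu, V. Sidoravicius and A. Sly, Rotationally invariant first passage percolation: concentration and scaling relations, arXiv:2312.14143.

\bibitem{BSS26} R. Basu, V. Sidoravicius and A. Sly, Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier, arXiv:2604.01214.

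\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm, First passage percolation has sublinear distance variance, \emph{Ann. Probab.} 31 (2003).

\bibitem{BK} J. van den Berg and H. Kesten, Inequalities for the time constant in first-passage percolation, \emph{Ann. Appl. Probab.} 3 (1993).

\bibitem{Ch} S. Chatterjee, A general method for lower bounds on fluctuations of random variables, \emph{Ann. Probab.} 47 (2019).

\bibitem{DRT} H. Duminil-Copin, A. Raoufi and V. Tassion, Exponential decay of connection probabilities for subcritical Voronoi percolation in $\bR^d$, \emph{Probab. Theory Related Fields} 173 (2019).

\bibitem{Dr} FPP-fluctuations repository, \emph{Two sources and the fluctuation scale in planar first-passage percolation} and \emph{A matching fluctuation lower bound for a planar scalar metric}, drafts, December 2026, as described in \cite{Sp}.

\bibitem{HP} O. H\"aggstr\"om and R. Pemantle, First passage percolation and a model for competing spatial growth, \emph{J. Appl. Probab.} 35 (1998).

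\bibitem{HW} J. M. Hammersley and D. J. A. Welsh, First-passage percolation, subadditive processes, stochastic networks, and generalized renewal theory, in \emph{Bernoulli, Bayes, Laplace Anniversary Volume}, Springer, 1965.

\bibitem{HN} C. D. Howard and C. M. Newman, Geodesics and spanning trees for Euclidean first-passage percolation, \emph{Ann. Probab.} 29 (2001).

\bibitem{J} K. Johansson, Shape fluctuations and random matrices, \emph{Comm. Math. Phys.} 209 (2000).

\bibitem{KPZ} M. Kardar, G. Parisi and Y.-C. Zhang, Dynamic scaling of growing interfaces, \emph{Phys. Rev. Lett.} 56 (1986).

\bibitem{K86} H. Kesten, Aspects of first passage percolation, \emph{Lecture Notes in Math.} 1180, Springer, 1986.

\bibitem{K93} H. Kesten, On the speed of convergence in first-passage percolation, \emph{Ann. Appl. Probab.} 3 (1993).

\bibitem{Ki} J. F. C. Kingman, The ergodic theory of subadditive stochastic processes, \emph{J. Roy. Statist. Soc. Ser. B} 30 (1968).

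\bibitem{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2018.

\bibitem{LNP} C. Licea, C. M. Newman and M. S. T. Piza, Superdiffusivity in first-passage percolation, \emph{Probab. Theory Related Fields} 106 (1996).

\bibitem{Me} M. V. Menshikov, Coincidence of critical points in percolation problems, \emph{Soviet Math. Dokl.} 33 (1986).

\bibitem{OSSS} R. O'Donnell, M. Saks, O. Schramm and R. Servedio, Every decision tree has an influential variable, in \emph{Proc. 46th IEEE FOCS}, 2005.

\bibitem{P} L. P. R. Pimentel, Asymptotics for first-passage times on Delaunay triangulations, \emph{Combin. Probab. Comput.} 20 (2011); arXiv:math/0510605.

\bibitem{PR} L. P. R. Pimentel and R. Rossignol, Greedy polyominoes and first-passage times on random Voronoi tilings, \emph{Electron. J. Probab.} 17 (2012).

\bibitem{Sp} M. Spece, A strict inequality for the time constant of planar random metrics, with an application to proposed variance bounds of order $n^{2/3}$, arXiv:2612.45403.

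\bibitem{VW} M. Q. Vahidi-Asl and J. C. Wierman, First-passage percolation on the Voronoi tessellation and Delaunay triangulation, in \emph{Random Graphs '87}, Wiley, 1990.

\end{thebibliography}

\end{document}
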